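# Kronecker blocks, Casimir functions, and Dixmier's fourth problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finite-dimensional complex algebraic Lie algebra whose field of rational Casimir functions is not stably rational. Thus the center of its enveloping field is not purely transcendental, and Dixmier's fourth problem has a negative answer. The coadjoint action of the corresponding group is a linear representation of a connected algebraic group with a non-rational field of invariants.

The construction shares a property with Kronecker pencils of Poisson brackets: the brackets are linear in the parameter, while their Casimir functions may have any degree in it. We let the parameter run over a representation with an open orbit. This allows us to realize, up to adding variables, fields of invariants of certain disconnected groups as fields of Casimir functions. For one of these groups we find a non-zero unramified cohomology class of degree 4.

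**Contents.** 0. Introduction. 1. Basic notions. 2. Overview. 3. The principal theorems. 4. Kronecker blocks with a vector parameter. 5. Casimir functions of a semidirect product. 6. Torsors and tied triples. 7. A test field. 8. Residues. 9. The counterexample. 10. Questions.

## 0. Introduction

The first invariant of a Poisson structure is its collection of *Casimir functions*. On the dual space of a complex Lie algebra $\mathfrak g$, the rational Casimir functions form a field $\operatorname{Cas}\mathfrak g$. This field is isomorphic to the center of the skew field of fractions of the enveloping algebra of $\mathfrak g$ [RV].

Problem 4 in Dixmier's book of 1974 [Dix] asks whether this center is always a purely transcendental extension of the ground field. In other words, can one always find independent Casimir functions through which all the others are expressed *rationally*?

This is so for reductive Lie algebras, by Chevalley's theorem, and for solvable ones [Ber]. Ooms [Oom] proved it for all Lie algebras of dimension at most 8. For algebraic Lie algebras a positive answer would follow from the Gelfand–Kirillov conjecture [GK]. That conjecture is false [AOV, Pre], but the obstructions found in these papers do not lie in the center.

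For algebraic $\mathfrak g$, Dixmier's question is a special case of the *rationality problem for connected groups*: is the field of invariants of a linear representation of a connected complex algebraic group always rational? See [PV, CTS] for surveys. For finite groups Saltman [Sal] found counterexamples by means of the unramified Brauer group. Bogomolov [Bog] showed that this obstruction vanishes for generically free representations of connected groups, and Merkurjev [Mer] proved vanishing theorems in degree 3. We know of no earlier counterexample over $\mathbb C$ to either problem. Here we answer both in the negative.

Our construction has a parallel in the work of Gelfand and Zakharevich [GZ] on bihamiltonian structures. They recognize an odd-dimensional pencil of Poisson brackets from a family of Casimir functions which is polynomial in the parameter $\lambda$. Their model, the *Kronecker block*, has constant coefficients and is linear in $\lambda$, yet its Casimir family has arbitrarily large degree. We go in the opposite direction. We prescribe a polynomial family of null-spaces, and build a family of constant brackets of degree one in $\lambda$ which has these null-spaces. Since the degree is one, treating $\lambda$ as a coordinate gives a Lie algebra.

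Several ingredients are borrowed. As an operation on matrices, lowering the degree in this way is the linearization trick which goes back to Higman [Hig]. Our treatment of semidirect products follows the pattern of Raïs [Rai]. Unramified cohomology of higher degree is due to Colliot-Thélène and Ojanguren [CTO]. Producing unramified classes from an exterior algebra by killing symbols is the method of Peyre [Pey]. Imposing relations between Brauer classes by dividing a product of groups by a central subgroup is a known device; see, for example, [CR].

The principal steps are:

1. equivariant Kronecker blocks with a vector parameter;
2. calculation of the Casimir functions of the resulting Lie algebras;
3. a description of torsors of central quotients of $S(O_2\times O_2\times O_2)^m$ by quaternion algebras;
4. a criterion for a product of two quaternion classes to be unramified;
5. a choice of the central quotient for which this product is not zero.

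## 1. Basic notions

Lie algebras, representations and algebraic groups are finite-dimensional and defined over $\mathbb C$. Algebraic groups are linear. Except for $\mathbb F_2$ and $\mathbb F_4$, all fields contain $\mathbb C$.

**Definition 1.1.** The *Lie–Poisson bracket* on $\mathfrak g^*$ is $\{f,h\}(s)=s([df|_s,dh|_s])$. The *Casimir field* $\operatorname{Cas}\mathfrak g$ consists of the rational functions $f$ on $\mathfrak g^*$ such that $\{f,h\}=0$ for all $h$.

If $\mathfrak g$ is the Lie algebra of a connected algebraic group $G$, then $\operatorname{Cas}\mathfrak g=\mathbb C(\mathfrak g^*)^G$.

**Definition 1.2.** A finitely generated field $F$ is *rational* if it is purely transcendental over $\mathbb C$. It is *stably rational* if $F(t_1,\dots,t_k)$ is rational for some independent variables $t_1,\dots,t_k$.

We calculate fields of invariants by the following statement.

**Theorem 1.3** (Rosenlicht; see [PV, §2]). *Let an algebraic group act on an irreducible variety. There are finitely many rational invariants which separate the orbits of the points of a dense open subset. Any finite set of rational invariants with this property generates the field of invariants.*

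**Example 1.4.** Take a space $X$ with coordinates $x_0,\dots,x_d$ and a space $Y$ with coordinates $y_1,\dots,y_d$. Define a skew-symmetric pairing on $X\oplus Y$ by declaring $X$ and $Y$ isotropic and putting
$$(x,y)_\lambda=\sum_{k=1}^d y_k\,(x_k-\lambda x_{k-1}).\tag{1.1}$$
Up to signs, this is the Kronecker block of dimension $2d+1$ from [GZ]. Its null-space is spanned by the vector $(1,\lambda,\dots,\lambda^d)\in X$. Regard the pairing as a constant Poisson bracket on the dual space. Then this vector is a Casimir function of degree $d$ in $\lambda$, and its coefficients form a Lenard chain.

We turn to the notions needed to prove that a field is not rational. Write $H^n(F)$ for the Galois cohomology group $H^n(F,\mathbb Z/2)$. The ring $H^*(F)$ is commutative. We write the group $H^1(F)=F^\times/F^{\times2}$ *additively*, and denote the cup product by juxtaposition. Since $-1$ is a square in $F$,
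$$aa=0\qquad\text{for all }a\in H^1(F).$$
Thus there is a ring homomorphism $\Lambda^*H^1(F)\to H^*(F)$. Exterior powers are taken over $\mathbb F_2$ unless another field is indicated.

An *$n$-symbol* is a product of $n$ elements of $H^1(F)$; it may be zero. The group $H^2(F)$ is the 2-torsion of the Brauer group, and 2-symbols are the classes of quaternion algebras. A quaternion algebra contains the quadratic étale algebra with class $a\in H^1(F)$ iff its own class is $ab$ for some $b\in H^1(F)$.

**Theorem 1.5.** *Let $F$ be a field.*

1. (Albert; [Lam, III.4.8].) *If $\alpha$, $\alpha'$ and $\alpha+\alpha'$ are 2-symbols, then $\alpha=ab$ and $\alpha'=ab'$ for some $a,b,b'\in H^1(F)$. In particular, $\alpha\alpha'=0$.*
2. (Voevodsky [Voe].) *The kernel of $\Lambda^*H^1(F)\to H^*(F)$ is generated, as an ideal, by its elements of degree 2.*
3. (Orlov–Vishik–Voevodsky [OVV, Theorem 2.1].) *For any $n$-symbol $s$, $n\ge2$, there is an extension $F'\supset F$ such that the kernel of $H^n(F)\to H^n(F')$ is spanned by $s$.*

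The second statement follows from the identification of $H^*(F)$ with Milnor $K$-theory modulo 2. In the third, $F'$ is the function field of the norm quadric of $s$, or $F$ itself if $s=0$.

Consider a discrete valuation of rank one on $F$ which is trivial on $\mathbb C$, with residue field $\kappa$. The completion of $F$ is isomorphic to $\kappa((\pi))$, and
$$H^n\bigl(\kappa((\pi))\bigr)=H^n(\kappa)\oplus\pi H^{n-1}(\kappa).\tag{1.2}$$
Here $\pi$ also denotes its class in $H^1$, and multiplication by $\pi$ is injective on $H^{n-1}(\kappa)$; see [GMS, Part I, §7]. The *residue* is defined by $\partial(y+\pi z)=z$. Its kernel is the subring $H^*(\kappa)$. The residue of a class in $H^n(F)$ is the residue of its image in the completion.

**Definition 1.6.** A class in $H^n(F)$ is *unramified* if its residue vanishes for every such valuation. These classes form the group $H^n_{\rm nr}(F)$.

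**Theorem 1.7** ([CTO, §1]). *For a finitely generated field $F$, the mapping $H^n_{\rm nr}(F)\to H^n_{\rm nr}(F(t))$ is an isomorphism. In particular, $H^n_{\rm nr}(F)=0$ for $n>0$ if $F$ is stably rational.*

Let a closed subgroup $\Gamma\subset GL_n$ act on $GL_n$ by left multiplication. Put $F_\Gamma=\mathbb C(GL_n)^\Gamma$. The generic fiber of $GL_n\to\Gamma\backslash GL_n$ is a $\Gamma$-torsor over $F_\Gamma$, called the *generic torsor*. A *cohomological invariant* of $\Gamma$ of degree $k$ assigns a class in $H^k(F)$ to each isomorphism class of $\Gamma$-torsors over each field $F$, compatibly with field extensions.

**Theorem 1.8** ([GMS, Part I, 5.3 and 12.3]). *A cohomological invariant which vanishes on the generic torsor vanishes on all torsors.*

## 2. Overview

Suppose that a connected group $L$ has an open orbit in a representation $V$. The stabilizer $N$ of a point $\lambda_0$ of this orbit need not be connected. A representation $U$ of $N$ defines a homogeneous vector bundle over the orbit, and the $L$-invariant functions on this bundle are the $N$-invariant functions on $U$. However, the bundle is not a linear representation of $L$. Its fiber over $\lambda$ is the kernel of a matrix whose degree in $\lambda$ may be large.

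In Section 4 we use a Kronecker block to lower this degree to one. In Section 5 we obtain a Lie algebra whose Casimir field is $\mathbb C(U\oplus U^*)^N$ with one added variable. What matters is that $U$ may have a kernel $Z\subset N$ which is *not normal in $L$*. Thus the invariants of $\Gamma=N/Z$ become available.

We apply this to a product $N$ of copies of $S(O_2\times O_2\times O_2)$. In Section 6 we show that a $\Gamma$-torsor gives triples of 2-symbols $a_1b_1$, $a_2b_2$, $a_3b_3$ with $a_1+a_2+a_3=0$. By choosing $Z$ one can impose any linear relations on these symbols.

In Section 7 we construct a field over which products of certain classes are determinants over $\mathbb F_4$. In Section 8 we show that the two conditions together, on triples and on determinants, force the products to be unramified. In Section 9 we choose $Z$ so that every $\Gamma$-torsor satisfies both conditions. The field of Section 7 then shows that the resulting invariant is not zero.

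## 3. The principal theorems

**Theorem 3.1.** *There is a connected algebraic group $G$ whose Lie algebra $\mathfrak g$ satisfies $H^4_{\rm nr}(\operatorname{Cas}\mathfrak g)\neq0$. In particular, the field $\operatorname{Cas}\mathfrak g=\mathbb C(\mathfrak g^*)^G$ is not stably rational. One can take*
$$\mathfrak g=(\mathfrak{so}_6\oplus\mathfrak{gl}_4\oplus\mathfrak{gl}_2)^{\oplus m}\ltimes\mathfrak q,$$
*where $\mathfrak q$ is two-step nilpotent.*

By the isomorphism of Rentschler and Vergne [RV] recalled in the introduction, this implies

**Corollary 3.2.** *The center of the enveloping field of $\mathfrak g$ is not a purely transcendental extension of $\mathbb C$.*

Theorem 3.1 combines two independent statements. The first produces Lie algebras with a prescribed Casimir field.

**Theorem 3.3.** *Let $V$ be a representation of a connected algebraic group $L$. Suppose that $\lambda_0\in V$ has an open orbit and a reductive stabilizer $N$, possibly disconnected. Let $U$ be a representation of $N$ in which some vector has a finite stabilizer. Then there is a connected algebraic group $G=L\ltimes Q$, with $Q$ unipotent of class at most two, such that*
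$$\operatorname{Cas}\mathfrak g\simeq\mathbb C(U\oplus U^*)^N(\tau),$$
*where $\tau$ is an independent variable.*

The proof occupies Sections 4 and 5. To state the second theorem, put
$$N_1=\{(g_1,g_2,g_3)\in O_2\times O_2\times O_2\mid \det g_1\det g_2\det g_3=1\}.$$
This group contains the central subgroup $C_1=\{\pm1\}^3$.

**Theorem 3.4.** *There are a number $m$ and a subgroup $Z\subset C_1^m$ such that the group $\Gamma=N_1^m/Z$ satisfies $H^4_{\rm nr}(F_\Gamma)\ne0$ for any embedding $\Gamma\subset GL_n$.*

The proofs of Theorems 3.4 and 3.1 are completed in Section 9.

## 4. Kronecker blocks with a vector parameter

In this section and the next, $L$, $V$, $\lambda_0$, $N$ and $U$ are as in Theorem 3.3.

**Lemma 4.1.** *There are representations $P$ and $P'$ of $L$, isomorphic as representations of $N$, and an $L$-equivariant polynomial mapping $\Pi\colon V\to\operatorname{Hom}(P,P')$, such that $\operatorname{Ker}\Pi(\lambda_0)\simeq U$ as a representation of $N$.*

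*Proof.* The representation $U$ embeds into a direct sum of copies of $\mathbb C[N]$, and the restriction $\mathbb C[L]\to\mathbb C[N]$ is onto. Hence $U$ is a subquotient of the restriction to $N$ of a finite-dimensional representation $P$ of $L$. Since $N$ is reductive, $P=U\oplus U'$ as a representation of $N$.

Let $p$ be the projection onto $U'$ along $U$. It commutes with $N$. Hence $g\lambda_0\mapsto gpg^{-1}$ is a regular equivariant mapping from the open orbit to $\operatorname{End}P$. Let $f\in\mathbb C[V]$ be the least common denominator of its matrix entries. It has no zeros on the orbit. It is unique up to a constant factor, so $f(g\lambda)=\chi(g)f(\lambda)$ for a character $\chi$ of $L$. Since $f(\lambda_0)\neq0$, the character $\chi$ is trivial on $N$.

Put $P'=P\otimes\chi$, and let $\Pi$ be the product of the above mapping and $f$. ∎

**Proposition 4.2.** *There are a representation $W$ of $L$ and skew-symmetric pairings $(\,,)_\lambda$ on $W$, $\lambda\in V$, such that*

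1. *$(w,w')_\lambda$ is a polynomial of degree at most one in $\lambda$;*
2. *$(gw,gw')_{g\lambda}=(w,w')_\lambda$ for all $g\in L$;*
3. *the null-space $W_0$ of $(\,,)_{\lambda_0}$ is isomorphic to $U\oplus U^*$ as a representation of $N$.*

*Proof.* Choose $d\ge\deg\Pi$, and put $X_k=V^{\otimes k}\otimes P$. Polarizing the homogeneous components of $\Pi$, we obtain $L$-equivariant linear mappings $\Pi_k\colon X_k\to P'$ such that
$$\Pi(\lambda)x_0=\sum_{k=0}^d\Pi_k(\lambda^{\otimes k}\otimes x_0).$$
Put $X=X_0\oplus X_1\oplus\dots\oplus X_d$ and $X'=P'\oplus X_1\oplus\dots\oplus X_d$. Define $M(\lambda)\colon X\to X'$ by
$$M(\lambda)(x_0,\dots,x_d)=\Bigl(\sum_{k=0}^d\Pi_kx_k,\ \ x_1-\lambda\otimes x_0,\ \dots,\ x_d-\lambda\otimes x_{d-1}\Bigr).\tag{4.1}$$
This mapping is equivariant, and has degree at most one in $\lambda$. A vector is in its kernel iff $x_k=\lambda^{\otimes k}\otimes x_0$ for all $k$ and $\Pi(\lambda)x_0=0$. Thus $\operatorname{Ker}M(\lambda_0)\simeq U$. The representations $X$ and $X'$ of $N$ are isomorphic and completely reducible, so $\operatorname{Coker}M(\lambda_0)\simeq U$ as well.

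Let $Y=(X')^*$ and $W=X\oplus Y$. Put
$$(x+y,\ \tilde x+\tilde y)_\lambda=\langle\tilde y,M(\lambda)x\rangle-\langle y,M(\lambda)\tilde x\rangle .$$
The first two properties are clear. The null-space at $\lambda_0$ is $\operatorname{Ker}M(\lambda_0)\oplus(\operatorname{Coker}M(\lambda_0))^*$, which gives the third. ∎

**Remark 4.3.** Take $V=P=\mathbb C$ and omit the first component in (4.1). The result is exactly the block (1.1). In general, the last $d$ components generate the family $\lambda^{\otimes k}\otimes x_0$, and the first one imposes the polynomial condition $\Pi(\lambda)x_0=0$ by an equation with constant coefficients.

## 5. Casimir functions of a semidirect product

Here we prove Theorem 3.3. Let $\mathfrak a$ be the space of polynomials of degree at most one on $V$. Make $\mathfrak q=W\oplus\mathfrak a$ into a Lie algebra by declaring $\mathfrak a$ central and putting
$$[w,w']=\bigl(\lambda\mapsto(w,w')_\lambda\bigr)\in\mathfrak a .$$
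All double commutators vanish, so the Jacobi identity holds. By Proposition 4.2(2), the group $L$ acts on $\mathfrak q$ by automorphisms. Let $Q$ be the unipotent group with Lie algebra $\mathfrak q$, and let $G=L\ltimes Q$. This group is connected, and $\mathfrak g=\mathfrak l\oplus W\oplus\mathfrak a$.

Choose an $N$-invariant complement $W_1$ to $W_0$ in $W$. Identify $W_0^*$ with the space of linear functions on $W$ which vanish on $W_1$. For $\tau\in\mathbb C^\times$ and $\varphi\in W_0^*$, define $s_{\tau,\varphi}\in\mathfrak g^*$ by
$$s_{\tau,\varphi}(\eta+w+\zeta)=\varphi(w)+\tau\zeta(\lambda_0),\qquad\eta\in\mathfrak l,\quad w\in W,\quad\zeta\in\mathfrak a .$$
These points form an irreducible subvariety $\Sigma\simeq\mathbb C^\times\times W_0^*$. The group $N$ preserves $\Sigma$, and acts on it by $g\,s_{\tau,\varphi}=s_{\tau,g\varphi}$.

**Lemma 5.1.** *The set $G\Sigma$ is dense in $\mathfrak g^*$.*

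*Proof.* Since $W_0^*\simeq U\oplus U^*$, we can choose $\varphi$ with a finite stabilizer in $N$. Put $s=s_{1,\varphi}$. It is enough to show that the tangent spaces at $s$ to $\Sigma$ and to the orbit $Gs$ span $\mathfrak g^*$.

Suppose that $A=\eta+w+\zeta\in\mathfrak g$ annihilates both spaces. This means that
$$s([A,\mathfrak g])=0,\qquad w\in W_1,\qquad\zeta(\lambda_0)=0 .$$
The equation $s([A,\mathfrak a])=0$ gives $\eta\lambda_0=0$, so $\eta$ is in the Lie algebra of $N$. The equation $s([A,W])=0$ reads
$$\varphi(\eta w')+(w,w')_{\lambda_0}=0\qquad\text{for all }w'\in W.\tag{5.1}$$
Taking $w'\in W_0$, we see that $\eta$ annihilates $\varphi$. Hence $\eta=0$. Now (5.1) gives $w\in W_0$, so $w=0$.

Finally, the equation $s([\zeta,\mathfrak l])=0$ says that the linear part of $\zeta$ vanishes on $\mathfrak l\lambda_0=V$. Since $\zeta(\lambda_0)=0$, we get $\zeta=0$. Thus $A=0$. ∎

**Lemma 5.2.** *Two points of $\Sigma$ lie in the same $G$-orbit iff they lie in the same $N$-orbit.*

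*Proof.* Suppose that $s_{\tau',\varphi'}=gq\,s_{\tau,\varphi}$ with $g\in L$ and $q\in Q$. The adjoint action of an element of $Q$ fixes $\mathfrak a$ pointwise, and sends $w\in W$ to $w+[w',w]$ for a certain $w'\in W$. If $w\in W_0$, the polynomial $[w',w]$ vanishes at $\lambda_0$. Hence $q\,s_{\tau,\varphi}$ and $s_{\tau,\varphi}$ agree on $W_0\oplus\mathfrak a$.

Restricting our equation to $\mathfrak a$, we get $\tau'\zeta(\lambda_0)=\tau\zeta(g\lambda_0)$ for all $\zeta\in\mathfrak a$. Thus $\tau'=\tau$ and $g\in N$. Restricting it to $W_0$, we get $\varphi'=g\varphi$. The converse is obvious. ∎

*Proof of Theorem 3.3.* The domain of a $G$-invariant rational function on $\mathfrak g^*$ is open and $G$-invariant. By Lemma 5.1 it meets $\Sigma$. Thus restriction defines an embedding of fields $\mathbb C(\mathfrak g^*)^G\to\mathbb C(\Sigma)^N$.

Choose finitely many invariants which separate the orbits in a dense open $G$-invariant subset of $\mathfrak g^*$. This subset also meets $\Sigma$. By Lemma 5.2, the restrictions of these invariants separate the $N$-orbits in a dense open subset of $\Sigma$. By Theorem 1.3 they generate $\mathbb C(\Sigma)^N$. Hence
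$$\operatorname{Cas}\mathfrak g\simeq\mathbb C(\Sigma)^N=\mathbb C(W_0^*)^N(\tau),$$
and $W_0^*\simeq U\oplus U^*$. ∎

The group $N_1$ arises as a stabilizer in the following way.

**Example 5.3.** Let $L_1=SO_6\times GL_4\times GL_2$ act on
$$V_1=\operatorname{Hom}(\mathbb C^4,\mathbb C^6)\oplus\operatorname{Hom}(\mathbb C^2,\mathbb C^4).$$
A pair of injective mappings determines a flag of subspaces of dimensions 2 and 4 in $\mathbb C^6$. The group $GL_4\times GL_2$ acts simply transitively on the pairs with a given flag. The flags on both members of which the quadratic form is non-degenerate form a dense open set. They correspond to ordered decompositions of $\mathbb C^6$ into three orthogonal planes, and $SO_6$ acts on these decompositions transitively, with stabilizer $N_1$.

Thus the connected group $L_1$ has an open orbit in $V_1$, with a stabilizer isomorphic to the reductive group $N_1$.

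## 6. Torsors and tied triples

**Definition 6.1.** Three classes $\alpha_1,\alpha_2,\alpha_3\in H^2(F)$ are *tied* if one can write $\alpha_k=a_kb_k$, where $a_k,b_k\in H^1(F)$ and $a_1+a_2+a_3=0$.

Let $J$ be a finite set and $I=J\times\{1,2,3\}$. Put $N=N_1^J$ and $C=C_1^J=\{\pm1\}^I$. The characters of $C$ form the space $\mathbb F_2^I$. Given a subspace $R\subset\mathbb F_2^I$, let $Z\subset C$ be the common kernel of the characters in $R$, and put $\Gamma=N/Z$.

**Proposition 6.2.** *There are cohomological invariants $\alpha_i$, $i\in I$, of the group $\Gamma$, of degree 2, whose values on any torsor satisfy the following conditions:*

1. *for each $j\in J$, the classes $\alpha_{j,1},\alpha_{j,2},\alpha_{j,3}$ are tied;*
2. *$\sum_ir_i\alpha_i=0$ for each $r\in R$.*

*Conversely, any collection of classes in $H^2(F)$ which satisfies these conditions comes from a $\Gamma$-torsor over $F$.*

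*Proof.* We use the exact sequences of non-abelian Galois cohomology [Ser, I.5.5 and I.5.7].

Realize $O_2\subset GL_2$ as the group generated by the matrices $\operatorname{diag}(t,t^{-1})$ and the transposition of coordinates. Then $\overline O=O_2/\{\pm1\}$ is the normalizer of the diagonal torus in $PGL_2$. This is the group of automorphisms of the algebra of $2\times2$ matrices which preserve the diagonal subalgebra. Hence an $\overline O$-torsor over $F$ is the same as a quaternion algebra together with a quadratic étale subalgebra.

The homomorphism $\det\colon\overline O\to\{\pm1\}$ describes the action on the diagonal subalgebra. Thus it sends a torsor to the class $a\in H^1(F)$ of its quadratic subalgebra. Comparison with the extension $GL_2\to PGL_2$ shows that the connecting mapping of the central extension $O_2\to\overline O$ sends a torsor to the class $\alpha\in H^2(F)$ of its quaternion algebra. The pairs $(a,\alpha)$ which occur are therefore exactly those with $\alpha\in aH^1(F)$.

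The group $N_1/C_1$ is the kernel of the product of determinants $\overline O{}^{\,3}\to\{\pm1\}$. Hence three $\overline O$-torsors come from an $N_1/C_1$-torsor iff $a_1+a_2+a_3=0$. It follows that the image of the connecting mapping
$$\delta\colon H^1(F,N/C)\to H^2(F,C)=H^2(F)^I$$
consists exactly of the collections which satisfy condition 1.

Now consider the central extension $1\to C/Z\to\Gamma\to N/C\to1$. An $N/C$-torsor comes from a $\Gamma$-torsor iff its image under $\delta$ becomes zero in $H^2(F,C/Z)$. The group of characters of $C/Z$ is $R$, so this is condition 2. It remains to define the $\alpha_i$ as the components of the composition of $H^1(F,\Gamma)\to H^1(F,N/C)$ with $\delta$. ∎

## 7. A test field

From now on $E=\mathbb F_4^4$, with the standard basis $e_1,\dots,e_4$. We also regard $E$ as an 8-dimensional space over $\mathbb F_2$, and $\Lambda^kE$ denotes its exterior power over $\mathbb F_2$. The determinant over $\mathbb F_4$ defines an $\mathbb F_2$-linear mapping
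$$\det\colon\Lambda^4E\to\mathbb F_4 .$$
Denote its kernel by $D$.

**Lemma 7.1.** *The space $D$ is spanned by the products $u_1\wedge u_2\wedge u_3\wedge u_4$ of vectors which are linearly dependent over $\mathbb F_4$.*

*Proof.* Let $D'\subset D$ be the span of these products. Replacing $u_i$ by $u_i+\mu u_j$, where $j\ne i$ and $\mu\in\mathbb F_4$, changes $u_1\wedge\dots\wedge u_4$ by an element of $D'$. Elementary matrices generate $SL_4(\mathbb F_4)$, so such replacements carry any basis with determinant $\nu$ to the basis $\nu e_1,e_2,e_3,e_4$. Therefore
$$\omega\equiv(\det(\omega)\,e_1)\wedge e_2\wedge e_3\wedge e_4\pmod{D'}$$
for every decomposable $\omega\in\Lambda^4E$. Both sides are additive in $\omega$, so the congruence holds for all $\omega$. Hence $D=D'$. ∎

**Proposition 7.2.** *There are a field $K$ and an embedding $E\subset H^1(K)$ such that the kernel of the product mapping $\Lambda^4E\to H^4(K)$ is $D$.*

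*Proof.* Let $K_0=\mathbb C(t_1,\dots,t_8)$, and identify $E$ with the span of the classes of $t_1,\dots,t_8$ in $H^1(K_0)$. Applying (1.2) repeatedly to the field $\mathbb C((t_1))\dots((t_8))$, we see that $\Lambda^4E\to H^4(K_0)$ is injective. By Lemma 7.1, the image of $D$ is spanned by 4-symbols $s_1,\dots,s_r$.

Theorem 1.5(3) gives fields $K_0\subset K_1\subset\dots\subset K_r$ such that the kernel of $H^4(K_{i-1})\to H^4(K_i)$ is spanned by the image of $s_i$. If $y\in H^4(K_0)$ vanishes over $K_i$, then $y$ or $y+s_i$ vanishes over $K_{i-1}$. By induction, the kernel of $H^4(K_0)\to H^4(K_i)$ is spanned by $s_1,\dots,s_i$. Put $K=K_r$.

Any non-zero $u\in E$ belongs to an $\mathbb F_4$-basis, and the product of this basis is not zero in $H^4(K)$. Thus $E\to H^1(K)$ is injective. ∎

The relations $D$ have degree 4, whereas Proposition 6.2 allows only relations of degree 2. To pass from one kind to the other we enlarge $E$.

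**Lemma 7.3.** *There is a finite subgroup $E'$, $E\subset E'\subset H^1(K)$, such that the kernel $R'$ of the product mapping $\Lambda^2E'\to H^2(K)$ satisfies*
$$D\subset R'\wedge\Lambda^2E' .$$

*Proof.* By Theorem 1.5(2), each element of the finite set $D$ is a finite sum of products $\rho\wedge\omega$, where $\rho,\omega\in\Lambda^2H^1(K)$ and $\rho$ maps to zero in $H^2(K)$. Let $E'$ be generated by $E$ and by the finitely many elements of $H^1(K)$ needed to write all these $\rho$ and $\omega$. ∎

## 8. Residues

**Definition 8.1.** A *determinantal system* over a field $F$ is a linear mapping $\alpha\colon\Lambda^2E\to H^2(F)$ with the following properties:

1. if $p_k,q_k\in E$ and $p_1+p_2+p_3=0$, then the classes $\alpha(p_k\wedge q_k)$, $k=1,2,3$, are tied;
2. there is an additive mapping $x\colon\mathbb F_4\to H^4(F)$ such that $\alpha(\omega)\alpha(\omega')=x(\det(\omega\wedge\omega'))$ for all $\omega,\omega'\in\Lambda^2E$.

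The class $x(1)=\alpha(e_1\wedge e_2)\,\alpha(e_3\wedge e_4)$ is the *volume* of the system.

By the first property, each $\alpha(p\wedge q)$ is a 2-symbol. We do not assume that $\alpha$ is induced by a linear mapping $E\to H^1(F)$.

**Theorem 8.2.** *The volume of any determinantal system is unramified.*

A determinantal system remains determinantal over any extension of the field. Hence, for the rest of this section, we may assume that $F=\kappa((\pi))$. We need to show that $\partial x(1)=0$.

Call $a\in H^1(F)$ *even* if $a\in H^1(\kappa)$, and *odd* otherwise. If $a$ is odd and $y\in H^*(\kappa)$, then $\partial(ay)=y$.

**Lemma 8.3.** *Let $\beta=ab$ be a 2-symbol, and let $c=\partial\beta\in H^1(\kappa)$.*

1. *If $a$ is odd, then $\beta=ac$.*
2. *If $a$ is even, then $c=0$ or $c=a$.*
3. *If $\beta'$ is another 2-symbol with $\partial\beta'=c$, then $\partial(\beta\beta')=0$.*

*Proof.* Let $a$ be odd. Since $ab=a(a+b)$, we may assume that $b$ is even, and then $c=b$. Let $a$ be even. Then $c=0$ for even $b$, and $c=a$ for odd $b$.

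For the last statement, suppose first that $c=0$. Then $\beta$, $\beta'$ and their product lie in $H^*(\kappa)$. If $c\neq0$, the first two statements show that both $\beta$ and $\beta'$ are multiples of $c$. Hence $\beta\beta'=0$. ∎

**Lemma 8.4.** *Let $\beta_1,\beta_2,\beta_3$ be tied classes with residues $c_1,c_2,c_3$. Suppose that $c_1$, $c_2$, $c_3$ and $c_1+c_2+c_3$ are all non-zero. Then $\partial(\beta_k\beta_l)=c_1c_2c_3$ for some $k\ne l$.*

*Proof.* Write $\beta_k=a_kb_k$ with $a_1+a_2+a_3=0$. If all the $a_k$ were even, Lemma 8.3(2) would give $c_k=a_k$, hence $c_1+c_2+c_3=0$. So exactly two of them are odd, say $a_1$ and $a_2$. Lemma 8.3 gives $\beta_1=a_1c_1$, $\beta_2=a_2c_2$ and $a_3=c_3$. Since $a_1a_2=a_1(a_1+a_3)=a_1a_3$, we obtain
$$\beta_1\beta_2=a_1c_1c_2c_3 .$$
The residue of this class is $c_1c_2c_3$. ∎

Let $u_1,\dots,u_4$ be a basis of $E$ over $\mathbb F_4$ with determinant 1. Put
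$$(f_1,h_1)=(u_3,u_4),\qquad(f_2,h_2)=(u_4,u_3+u_4),\qquad(f_3,h_3)=(u_3+u_4,u_3).$$
Then $f_k\wedge h_k=u_3\wedge u_4$ for each $k$, and $\sum f_k=\sum h_k=0$. Associate with the basis five elements of $\Lambda^2E$:
$$d_0=u_1\wedge u_2,\qquad d_\infty=u_3\wedge u_4,\qquad d_k=(u_1+f_k)\wedge(u_2+h_k),\quad k=1,2,3.\tag{8.1}$$

**Lemma 8.5.** *Let $\alpha$ be a determinantal system with $\partial x(1)\ne0$. For any basis with determinant 1, the linear mapping $c=\partial\circ\alpha$ vanishes on at least one of the five elements (8.1).*

*Proof.* Suppose that it vanishes on none of them. Fix $k\in\{1,2,3\}$. We have
$$d_0+d_\infty+d_k=m_k,\qquad\text{where }m_k=u_1\wedge h_k+f_k\wedge u_2 .$$
The exterior product of the two summands of $m_k$ is $u_1\wedge u_2\wedge u_3\wedge u_4$. Hence the product of the 2-symbols $\alpha(u_1\wedge h_k)$ and $\alpha(f_k\wedge u_2)$ is $x(1)$. By Lemma 8.3(3), these symbols have different residues. Thus $c(m_k)\neq0$.

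Since $d_\infty=f_k\wedge h_k$ and $u_1+f_k+(u_1+f_k)=0$, the classes $\alpha(d_0)$, $\alpha(d_\infty)$, $\alpha(d_k)$ are tied. Moreover,
$$d_0\wedge d_\infty=d_0\wedge d_k=d_\infty\wedge d_k=u_1\wedge u_2\wedge u_3\wedge u_4,$$
so the product of any two of these classes is $x(1)$. Lemma 8.4 now gives
$$\partial x(1)=c(d_0)\,c(d_\infty)\,c(d_k)=c(d_0)\,c(d_\infty)\,c(m_k).$$
The second equality holds because squares of elements of $H^1(\kappa)$ vanish.

Add these identities for $k=1,2,3$. On the left we get $3\,\partial x(1)=\partial x(1)$. On the right we get zero, since $m_1+m_2+m_3=0$. This is a contradiction. ∎

*Proof of Theorem 8.2.* Suppose that $\partial x(1)\ne0$, and let $c=\partial\circ\alpha$. Composing $\partial\circ x$ with a suitable linear function on $H^3(\kappa)$, we obtain an additive mapping $\ell\colon\mathbb F_4\to\mathbb F_2$ such that $\ell(1)=1$, and $\ell(\nu)=0$ whenever $\partial x(\nu)=0$.

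Let $B=\Lambda^2_{\mathbb F_4}E$, and denote the natural projection $\Lambda^2E\to B$ by $\omega\mapsto\bar\omega$. The formula $\langle\bar\omega,\bar\omega'\rangle=\det(\omega\wedge\omega')$ defines a non-degenerate $\mathbb F_4$-bilinear form on $B$. Hence $\ell\circ\langle\,,\rangle$ is a non-degenerate $\mathbb F_2$-bilinear form on $B$. The dimension of $B$ over $\mathbb F_2$ is 12.

Let $\mathcal D\subset B$ be the set of non-zero decomposable elements. The group $SL_4(\mathbb F_4)$ acts on $\mathcal D$ transitively, and
$$|\mathcal D|=\frac{(4^4-1)(4^4-4)}{|SL_2(\mathbb F_4)|}=\frac{255\cdot252}{60}=1071 .$$
Let $\mathcal D_0\subset\mathcal D$ consist of the elements which can be written as $\bar\omega$ with $c(\omega)=0$. If $c(\omega)=c(\omega')=0$, then the class $x(\det(\omega\wedge\omega'))=\alpha(\omega)\alpha(\omega')$ has zero residue. Thus the $\mathbb F_2$-span of $\mathcal D_0$ is totally isotropic for $\ell\circ\langle\,,\rangle$. Its dimension is at most 6, so $|\mathcal D_0|\le63$.

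Now choose a basis with determinant 1 uniformly at random. The image in $B$ of each of the five elements (8.1) lies in $\mathcal D$, and depends on the basis $SL_4(\mathbb F_4)$-equivariantly. Hence each of these images is uniformly distributed on $\mathcal D$. By Lemma 8.5, at least one of them always lies in $\mathcal D_0$. Therefore
$$1071=|\mathcal D|\le5\,|\mathcal D_0|\le315,$$
which is a contradiction. ∎

**Remark 8.6.** One cannot replace $\mathbb F_4$ by $\mathbb F_2$. The last inequality would become $35\le5\cdot7$, which is true. Accordingly, the products of the classes of $t_1,\dots,t_4$ over $\mathbb C(t_1,\dots,t_4)$ form a system of this kind, and its volume is ramified.

## 9. The counterexample

*Proof of Theorem 3.4.* Take $K$, $E'$ and $R'$ from Section 7. Let $J$ be the finite set of all sequences
$$j=(p_1,q_1,p_2,q_2,p_3,q_3)\in(E')^6\qquad\text{with }p_1+p_2+p_3=0 .$$
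Put $m=|J|$ and $I=J\times\{1,2,3\}$. Define a linear mapping $\sigma\colon\mathbb F_2^I\to\Lambda^2E'$ by sending the basis vector with index $(j,k)$ to $p_k\wedge q_k$. Every $p\wedge q$ occurs in this way, for instance for $j=(p,q,p,0,0,0)$. Thus $\sigma$ is onto. Let $R=\sigma^{-1}(R')$, and let $\Gamma$ be the corresponding group from Section 6.

Consider a $\Gamma$-torsor over a field $F$, with the classes $\alpha_i$ of Proposition 6.2. They define a linear mapping $\mathbb F_2^I\to H^2(F)$ which vanishes on $R\supset\operatorname{Ker}\sigma$. It therefore descends to a linear mapping
$$\alpha\colon\Lambda^2E'\to H^2(F),\qquad\alpha(R')=0 .$$
By the choice of $J$, the classes $\alpha(p_k\wedge q_k)$ are tied whenever $p_1+p_2+p_3=0$. In particular, each $\alpha(p\wedge q)$ is a 2-symbol.

We claim that the restriction of $\alpha$ to $\Lambda^2E$ is a determinantal system. Only the second property in Definition 8.1 remains to be checked. The classes $\alpha(p\wedge q)$, $\alpha(p\wedge q')$ and their sum $\alpha(p\wedge(q+q'))$ are 2-symbols. By Theorem 1.5(1),
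$$\alpha(p\wedge q)\,\alpha(p\wedge q')=0\qquad\text{for all }p,q,q'\in E' .$$
Thus the multilinear expression $\alpha(u_1\wedge u_2)\,\alpha(u_3\wedge u_4)$ vanishes whenever two adjacent arguments coincide. Hence it is alternating, and defines a linear mapping
$$\alpha^{(2)}\colon\Lambda^4E'\to H^4(F),\qquad\alpha^{(2)}(\omega\wedge\omega')=\alpha(\omega)\alpha(\omega').$$
This mapping vanishes on $R'\wedge\Lambda^2E'$, hence on $D$ by Lemma 7.3. Its restriction to $\Lambda^4E$ therefore factors through $\det$, which proves the claim.

The volume
$$\xi=\alpha(e_1\wedge e_2)\,\alpha(e_3\wedge e_4)$$
is a product of two of the invariants $\alpha_i$, so it is a cohomological invariant of $\Gamma$ of degree 4. By Theorem 8.2, all its values are unramified.

It remains to show that $\xi$ is not zero. Over the field $K$, consider the products $\alpha_{j,k}=p_kq_k\in H^2(K)$. They are tied for each $j$, and they satisfy the relations $R$ by the definition of $R'$. By Proposition 6.2 they come from a $\Gamma$-torsor over $K$. The value of $\xi$ on this torsor is $e_1e_2e_3e_4$, which is not zero by Proposition 7.2. By Theorem 1.8, the value of $\xi$ on the generic torsor is a non-zero element of $H^4_{\rm nr}(F_\Gamma)$. ∎

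*Proof of Theorem 3.1.* Let $\Gamma=N_1^m/Z$ be the group from Theorem 3.4, and choose an embedding $\Gamma\subset GL_n$. By Example 5.3, the connected group $L=L_1^m$ has an open orbit in $V=V_1^{\oplus m}$, with stabilizer $N=N_1^m$.

Let $U$ be the space of $n\times n$ matrices, on which $N$ acts through $\Gamma$ by left multiplication. The stabilizer of the identity matrix is the finite group $Z$. Theorem 3.3 gives a connected group $G=L\ltimes Q$ such that
$$\operatorname{Cas}\mathfrak g\simeq\mathbb C(U\oplus U^*)^\Gamma(\tau).$$

The action of $\Gamma$ on $U^*$ extends to $GL_n$. On the open subset $GL_n\times U^*$ of $U\oplus U^*$, make the change of variables $(g,y)\mapsto(g,g^{-1}y)$. After this change, $\Gamma$ acts on the first factor only. Hence $\operatorname{Cas}\mathfrak g$ is a purely transcendental extension of $F_\Gamma$, of transcendence degree $n^2+1$. By Theorems 3.4 and 1.7, $H^4_{\rm nr}(\operatorname{Cas}\mathfrak g)\ne0$, and this field is not stably rational. ∎

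## 10. Questions

The subgroup $Z$ fixes $\Sigma$ pointwise, and it is not normal in $G$. The example depends on this. A torsor which lifts from $\Gamma$ to $N$ has all $\alpha_i=0$, so our invariant disappears if $U$ is replaced by a faithful representation of $N$. In particular, Theorem 3.1 says nothing about *generically free* representations of connected groups. The unipotent radical is also essential to the construction, since it carries the Kronecker blocks.

**Question 1.** Can a class of the above kind occur in the field of invariants of a linear representation of a connected *reductive* group?

We made no attempt to keep the numbers $m$, $n$ and $d$ small, and the dimension of our Lie algebra is very large. By [Oom], the dimension of any counterexample is at least 9.

**Question 2.** What is the least dimension of a complex Lie algebra with a non-rational Casimir field?

**Question 3.** Can $H^2_{\rm nr}(\operatorname{Cas}\mathfrak g)$ or $H^3_{\rm nr}(\operatorname{Cas}\mathfrak g)$ be non-zero?
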